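\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\X{\mathcal{X}}
\def\E{\mathcal{E}}
\def\NN{\mathcal{N}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\re{\operatorname{Re}}
\def\pv{\mathrm{p.v.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Defocusing mKdV with critical and supercritical data]{On global solutions of the defocusing mKdV equation with general initial data of critical and supercritical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q53, 37K10, 33E17, 30D15}
\keywords{Modified Korteweg--de Vries equation, critical regularity, self-similar solution, Jost solution, entire function}

\begin{abstract}
Dunst and Kokocki found a self-similar solution of the real defocusing mKdV equation with initial value $a\delta+b\,\pv(1/x)$, $|b|<1$. We extend the solution map continuously to all data $\vp'+g$ with $\cosh\vp-1\in L^1$ and $g\in L^2$. These include the data above, all finite measures, all of $H^{-1/2}$, and data of supercritical regularity. The solutions are global, and they are smooth for $t>0$ if the datum belongs to $H^\infty$ near $+\infty$. As consequences, the self-similar solutions are stable for all admissible $a,b$, and the equation is well-posed in $H^s(\R)$ exactly when $s\ge-1/2$. The proof combines a conservation law with positive flux and a comparison principle for limits of Jost solutions.
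\end{abstract}

\maketitle

\section{Introduction}

We consider real-valued solutions of the defocusing modified Korteweg--de Vries (mKdV) equation
\begin{equation}\label{mkdv}
u_t+u_{xxx}-\tfrac32u^2u_x=0,\qquad u(0)=u_0,\qquad x\in\R.
\end{equation}
The equation is invariant under $u\mapsto\lambda u(\lambda^3t,\lambda x)$. Critical classes for this scaling include $H^{-1/2}(\R)$, the finite measures, and the distributions with bounded Fourier transform. The scale invariant data are
\[
u_{a,b}:=a\,\delta+b\,\pv(1/x),\qquad a,b\in\R .
\]

Kenig, Ponce and Vega \cite{KPV} proved local well-posedness in $H^s$ for $s\ge1/4$, and Gr\"unrock and Vega \cite{GV} treated almost critical Fourier--Lebesgue spaces. Harrop-Griffiths, Killip and Vi\c{s}an \cite{HKV} proved global well-posedness in $H^s$ for all $s>-1/2$, meaning that the flow on the Schwartz class has a continuous extension. They also obtained ill-posedness at $s=-1/2$ for the complex equation and, in a weaker form, for the real focusing equation. The focusing flow does not extend to $\delta$ either \cite{BPS}. For \eqref{mkdv}, the optimality of the range $s>-1/2$ is recorded as unknown in the recent paper \cite{Ou}.

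The results at critical regularity that we know of concern self-similar solutions and their neighbourhoods. Let $v(x;\alpha,k)$ be the real Ablowitz--Segur solution of the Painlev\'e II equation $v''=xv+2v^3-\alpha$. It tends to $0$ as $x\to+\infty$. Dunst and Kokocki \cite[Theorem 1.1 and Section 5]{DK} proved that, for $a\in\R$ and $|b|<1$, the function
\begin{equation}\label{ss}
-2(3t)^{-1/3}v\big(x(3t)^{-1/3};\alpha,k\big),\qquad \alpha=-\tfrac b2,\quad k=-\cos(\pi\alpha)\tanh\tfrac a2,
\end{equation}
is a smooth solution for $t>0$ which tends to $u_{a,b}$ in $\mathcal S'$ as $t\to0^+$. Correia, C\^ote and Vega \cite{CCV} studied the flow at positive times in a critical space adapted to such solutions. Correia and C\^ote \cite{CC} constructed, locally in time and for both signs of the nonlinearity, solutions issuing from a small self-similar solution plus a subcritical perturbation.

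Our aim is to pass from the two-parameter family $u_{a,b}$ to general large data. Put
\[
\Lambda_\kappa:=(\kappa+\partial_x)^{-1},\qquad Q(\vp):=\int_\R(\cosh\vp-1)\,dx=2\|\sinh(\vp/2)\|_2^2 .
\]
Let $\E:=\{\vp: Q(\vp)<\infty\}$, with the metric $\|\sinh(\vp/2)-\sinh(\psi/2)\|_2$, and let
\[
\X:=\{u\in H^{-1}(\R):\Lambda_1u\in\E\},
\]
with the metric transported from $\E$. This is a complete metric space in which Schwartz functions are dense. By Lemma \ref{l-E}, it consists of the distributions $\vp'+g$ with $\vp\in\E$ and $g\in L^2$. Locally, the only requirement is that $\exp(\pm\int u)$ be integrable. For $u_{a,b}$ this says precisely that $|b|<1$. Since $L^2\cap L^\infty\subset\E$, the space $\X$ is not contained in any $H^s$ with $s>-1$. Our main result reads as follows.

\begin{theorem}\label{th-main}
For every $u_0\in\X$ there is a unique
\begin{equation}\label{space}
u\in C(\R;H^{-1}_{loc}(\R))\cap L^2_{loc}(\R^2)
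\end{equation}
such that every sequence of Schwartz solutions $u_n$ with $u_n(0)\to u_0$ in $\X$ converges to $u$ in the space \eqref{space}. The map $u_0\mapsto u$ is continuous, $\sup_tQ(\Lambda_1u(t))<\infty$, and $u(t)\to u_0$ in $\mathcal S'$ as $t\to0$. Moreover:
\begin{itemize}
\item[(a)] if $u_0\in L^2(x_0,\infty)$ for some $x_0$, then on $\{t>0\}$ the function $u$ belongs to $L^4_{loc}$ and solves \eqref{mkdv} in the sense of distributions;
\item[(b)] if $u_0\in H^m(x_0,\infty)$ for some $x_0$ and all $m$, then $u$ is a smooth solution on $\{t>0\}$.
\end{itemize}
\end{theorem}

We write $u(t)=S(t)u_0$. More can be said in the critical part of $\X$, namely
\[
\X_c:=\{u\in\X:[u]<\infty\},\qquad [u]:=\sup_{\kappa\ge1}\kappa\,Q(\Lambda_\kappa u).
\]
Here we use the following form of the equation, in which no cubic term appears:
\begin{equation}\label{weak}
\Phi_x=u,\qquad (e^{\pm\Phi})_t+(e^{\pm\Phi})_{xxx}=\tfrac32\big(e^{\pm\Phi}u^2\big)_x .
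\end{equation}
For smooth $\Phi$ it is equivalent to $\Phi_t+\Phi_{xxx}=\frac12\Phi_x^3$, whose $x$-derivative is \eqref{mkdv}.

\begin{theorem}\label{th-crit}
The class $\X_c$ contains every sum $\mu+h+f$, where $\mu$ is a finite signed measure, $h\in H^{-1/2}$, and either $\|\widehat f\|_\infty<\pi$, or $f$ is a finite sum $\sum_jb_j\,\pv(x-x_j)^{-1}$ with distinct $x_j$ and $|b_j|<1$.

The maps $S(t)$ form a group on $\X_c$, and $\sup_t[S(t)u_0]\le C([u_0])$. On each set $\{[u_0]\le K\}$ the map $u_0\mapsto u$ is continuous from the $H^{-1}$ topology to $C(\R;\X)$. For $u_0\in\X_c$ there is $\Phi\in C(\R;L^2_{loc})$ with $e^{\pm\Phi}(1+u^2)\in L^1_{loc}(\R^2)$ such that \eqref{weak} holds in $\mathcal D'(\R^2)$.
\end{theorem}

The solutions of \cite{DK} are particular orbits of this flow. Hence they are the limits of their regularizations, and they are stable on bounded time intervals under perturbations that are small in $\X$. No smallness of $a$ or $b$ is needed.

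\begin{theorem}\label{th-ss}
Let $a\in\R$. If $|b|<1$, then $S(t)u_{a,b}$ is given by \eqref{ss} for $t>0$. If $|b|\ge1$, then $u_{a,b}\notin\X$, and for no $\tau>0$ does \eqref{weak} have a solution on $(0,\tau)\times\R$ with $e^{\pm\Phi}(1+u^2)\in L^1_{loc}([0,\tau)\times\R)$ and $u(t)\to u_{a,b}$ in $\mathcal D'$ as $t\to0^+$.
\end{theorem}

Since $|\widehat{u_{0,1}}|=\pi$, the constant $\pi$ in Theorem \ref{th-crit} is optimal. We also determine the Sobolev threshold for \eqref{mkdv}.

\begin{theorem}\label{th-sob}
{\rm(a)} The map $u_0\mapsto u$ is continuous from $H^{-1/2}$ to $C(\R;H^{-1/2})$, and $\sup_t\|u(t)\|_{H^{-1/2}}\le C(\|u_0\|_{H^{-1/2}})$. These solutions belong to $L^3_{loc}(\R^2)$ and satisfy \eqref{mkdv} in $\mathcal D'(\R^2)$.

{\rm(b)} There are Schwartz solutions $u_n$ such that $u_n(0)\to0$ in $H^s$ for every $s<-1/2$, whereas $u_n(t)\not\to0$ in $\mathcal D'(\R)$ for every $t>0$.
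\end{theorem}

Three limitations should be stated. As in \cite{HKV}, uniqueness refers to limits of Schwartz solutions, and we do not prove unconditional uniqueness. For data in $\X\setminus\X_c$ that are not square integrable near $+\infty$, the solution is identified only as such a limit. Finally, we do not claim that boundedness of $\widehat u$ is propagated.

The proofs start from the substitution $u=\theta_x+2\kappa\sinh\theta$. This is the Riccati equation of the Lax operator, and it is the classical link between mKdV and the equation of Calogero, Degasperis and Fokas \cite{CD,Fo}. The conserved quantity $Q(\theta)$ is a form of the Szeg\H{o} entropy of Bessonov and Denisov \cite{BD1}, who applied it to $L^2$ solutions of NLS in \cite{BD2}. The space $\X$ is modelled on their Szeg\H{o} class. Densities built from Riccati variables or Green's functions, and the resulting flux estimates, were used in \cite{BK,HKV,Kl}. In our case the density and the flux are both nonnegative for data of any size, which gives compactness.

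The main difficulty is uniqueness of the limit. In place of the commuting flows of \cite{HKV}, we compare the entire transfer matrices of two limits. Describing integrable flows by such matrices is the viewpoint of Remling \cite{Re}, and transfer matrices are compared to prove uniqueness for the NLS hierarchy in \cite{Zh}. At our regularity the usual high energy asymptotics are unavailable. We replace them by a comparison principle (Proposition \ref{p-comp}), whose proof borrows the use of Cauchy transforms from the ordering theorem of de Branges \cite[Theorem 35]{dB}.

\medskip
\noindent{\bf Outline.} Section 2 contains the estimates for Schwartz solutions, and Section 3 the compactness and comparison results for transfer matrices. Theorems \ref{th-main}--\ref{th-sob} are proved in Sections 4--7. The Appendix collects elementary properties of $\E$ and $\X$ and a one-sided regularity estimate.

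\medskip
\noindent{\bf Notation and terminology.} We put $\widehat f(\xi)=\int e^{-ix\xi}f\,dx$, $\|\cdot\|_p=\|\cdot\|_{L^p(\R)}$, $\sigma_3=\operatorname{diag}(1,-1)$ and $\Pi=\{z\in\C:\re z>0\}$. A prime denotes $\partial_x$. The operator $\Lambda_\kappa$ is convolution with $e^{-\kappa x}\mathbf 1_{x>0}$. A \emph{Schwartz solution} is a solution of \eqref{mkdv} in $C^\infty(\R;\mathcal S)$; every Schwartz datum has exactly one (see \cite{Ka,HKV}). Convergence in $C(\R;Y)$ means uniform convergence on bounded time intervals. We write $A\lesssim B$ for $A\le CB$, and $C(\cdot)$ for a nondecreasing function that may change from line to line.

\section{The Lax pair approach for the mKdV equation}

Let $u$ be a Schwartz solution. Equation \eqref{mkdv} is the compatibility condition for
\begin{equation}\label{lax}
\Psi_x=\begin{pmatrix}u/2&z\\ z&-u/2\end{pmatrix}\Psi,\qquad
\Psi_t=\begin{pmatrix}V&z(W+u_x)\\ z(W-u_x)&-V\end{pmatrix}\Psi,
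\end{equation}
where $V=-\frac12u_{xx}+\frac14u^3-2z^2u$ and $W=\frac12u^2-4z^2$. Up to a constant change of basis, this is the Zakharov--Shabat system. We use its standard Jost solutions \cite{AKNS}. Namely, with $\Theta=zx-4z^3t$, the system \eqref{lax} has for $z\in\Pi$ the matrix solution
\[
Pe^{-\Theta\sigma_3},\qquad P=\begin{pmatrix}p_1^+&p_1^-\\-p_2^+&p_2^-\end{pmatrix},
\]
where the functions $p_j^\pm(t,x;z)$ are holomorphic in $z$, real for real $z$, and tend to $1$ as $x\to\pm\infty$, locally uniformly in $z$. The matrices in \eqref{lax} have trace zero, so $\det P$ does not depend on $(t,x)$.

\begin{lemma}\label{l-jost}
We have $\re(p_1^\pm\overline{p_2^\pm})\ge1$ in $\Pi$, and $p_j^\pm>0$ for $z=\kappa>0$. At $z=\kappa$, the functions $\theta^\pm_\kappa:=\log(p_1^\pm/p_2^\pm)$ are Schwartz in $x$ and satisfy
\begin{equation}\label{ric}
(\theta^\pm_\kappa)'=u\pm2\kappa\sinh\theta^\pm_\kappa,\qquad
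(\log p_1^\pm p_2^\pm)'=\mp2\kappa(\cosh\theta^\pm_\kappa-1).
\end{equation}
The number $R_\kappa=R_\kappa(u):=Q(\theta_\kappa^-)$ equals $Q(\theta_\kappa^+)$ and does not depend on $t$. Furthermore,
\begin{gather}
p_1^\pm p_2^\pm\le e^{2\kappa R_\kappa},\qquad \cosh\tfrac12(\theta^+_\kappa-\theta^-_\kappa)\le e^{\kappa R_\kappa},\label{jb}\\
|\kappa\,\partial_\kappa\theta_\kappa^\pm|^2\le1-e^{-2\kappa R_\kappa}.\label{pick}
\end{gather}
\end{lemma}

\begin{proof}
Dropping superscripts, the first equation of \eqref{lax} reads
\[
p_1'=\tfrac u2p_1\pm z(p_1-p_2),\qquad p_2'=-\tfrac u2p_2\mp z(p_1-p_2).
\]
Thus $(\re p_1\overline{p_2})'=\mp\re z\,|p_1-p_2|^2$. Integration from $\pm\infty$ gives the first inequality, and positivity follows by continuity in $x$. The same system gives \eqref{ric}. As $\sinh\theta/\theta\ge1$, we get $|\theta^\pm_\kappa|\le e^{-2\kappa|\cdot|}*|u|$, and differentiating \eqref{ric} shows that $\theta^\pm_\kappa$ is Schwartz. Next,
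\[
\det P(\kappa)=2(p_1^+p_2^+p_1^-p_2^-)^{1/2}\cosh\tfrac12(\theta_\kappa^+-\theta_\kappa^-).
\]
Letting $x\to\mp\infty$ and using \eqref{ric}, we find $\det P(\kappa)=2\exp(\kappa Q(\theta^\pm_\kappa))$. This proves the claims about $R_\kappa$, and also \eqref{jb}.

For \eqref{pick}, let $\gamma=\kappa\partial_\kappa\theta^\pm_\kappa$, $c=\cosh\theta^\pm_\kappa$ and $s=\sinh\theta^\pm_\kappa$. Then $\gamma'=\pm2\kappa(s+c\gamma)$, and $\gamma\to0$ at $\pm\infty$. Since $s^2=(c+1)(c-1)$,
\[
\mp(1-\gamma^2)'+2\kappa(c-1)(1-\gamma^2)=2\kappa\big[(c+1)\gamma^2+2s\gamma+c-1\big]\ge0 .
\]
Integration from $\pm\infty$ yields $1-\gamma^2\ge e^{-2\kappa R_\kappa}$.
\end{proof}

From now on we write $\theta_\kappa=\theta_\kappa^-$, $c_\kappa=\cosh\theta_\kappa$, $s_\kappa=\sinh\theta_\kappa$ and $\rho_\kappa=c_\kappa-1$. Thus
\begin{equation}\label{miura}
u=\theta_\kappa'+2\kappa s_\kappa,\qquad \|\theta_\kappa\|_2^2\le2R_\kappa,\qquad |s_\kappa|\le\rho_\kappa+\sqrt{2\rho_\kappa}.
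\end{equation}

\begin{lemma}\label{l-flux}
With $J_\kappa:=\frac32c_\kappa(\theta_\kappa')^2+2\kappa^2\rho_\kappa^2(\rho_\kappa+3)$, we have
\begin{gather}
\partial_t\rho_\kappa+\partial_x^3\rho_\kappa=\partial_xJ_\kappa,\label{law}\\
\sup_{y\in\R}\int_{-\tau}^\tau\int_y^{y+1}J_\kappa\,dx\,dt\lesssim(1+\tau)R_\kappa,\qquad\tau>0.\label{smooth}
\end{gather}
In particular, a bound on $R_1$ gives a bound on $u$ in $L^2_{loc}(\R^2)$.
\end{lemma}

\begin{proof}
We omit the index $\kappa$. Let $\psi_j=e^{\Theta}p_j^-$. By \eqref{lax},
\[
\partial_x\log(\psi_1\psi_2)=2\kappa c,\qquad \partial_t\log(\psi_1\psi_2)=2\kappa(Wc-u_xs).
\]
Hence $c_t=(Wc-u_xs)_x$. Substituting $u=\theta'+2\kappa s$, we obtain
\[
Wc-u_xs=-s\theta''+\tfrac12c(\theta')^2+2\kappa^2(c^3-3c)=-c''+J-4\kappa^2,
\]
which is \eqref{law}. For a smooth $\chi$ with bounded derivatives it follows that
\begin{equation}\label{tested}
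\frac d{dt}\int\rho\chi+\int J\chi'=\int\rho\chi''' .
\end{equation}
Taking $\chi$ bounded and nondecreasing, with $\chi'=1$ on $[y,y+1]$, gives \eqref{smooth}. The last claim follows from $u^2\lesssim1+J_1$.
\end{proof}

The next two lemmas concern a fixed time.

\begin{lemma}\label{l-equiv}
If $u=\vp'+g$ with $\vp,g\in\mathcal S$, then
\begin{equation}\label{Kf}
R_\kappa\lesssim Q(\vp)+\kappa^{-2}\|g\|_2^2 .
\end{equation}
Moreover,
\begin{equation}\label{equiv}
R_\kappa\lesssim Q(\Lambda_\kappa u)\le C(\kappa R_\kappa)R_\kappa,\qquad\|\Lambda_\kappa u-\theta_\kappa\|_\infty\le C(\kappa R_\kappa).
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega=\theta_\kappa-\vp$ and $\beta=\tanh(\omega/2)$. Then $\omega'+2\kappa s_\kappa=g$, $\int\beta\omega'=0$, and $c_\kappa-\cosh\vp=\beta(s_\kappa+\sinh\vp)$. Therefore
\[
R_\kappa-Q(\vp)=\int\beta\Big(\sinh\vp+\frac g{2\kappa}\Big).
\]
We have $|\beta|\le1$ and $\|\beta\|_2^2\lesssim R_\kappa+Q(\vp)$. Estimating $\sinh\vp$ as in \eqref{miura}, we get
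\[
R_\kappa\lesssim Q(\vp)+(R_\kappa+Q(\vp))^{1/2}\big(Q(\vp)^{1/2}+\kappa^{-1}\|g\|_2\big),
\]
and \eqref{Kf} follows. The choice $\vp=\Lambda_\kappa u$, $g=\kappa\vp$ gives the first bound in \eqref{equiv}.

Next, $\psi:=\Lambda_\kappa u-\theta_\kappa=\kappa\Lambda_\kappa(2s_\kappa-\theta_\kappa)$. By \eqref{miura} and Young's inequality,
\[
\|\psi\|_\infty\lesssim\kappa R_\kappa+(\kappa R_\kappa)^{1/2},\qquad\|\psi\|_2^2\lesssim R_\kappa(1+\kappa R_\kappa).
\]
Lemma \ref{l-E}(b) now completes the proof.
\end{proof}

\begin{lemma}\label{l-data}
Let $u_n\in\mathcal S$ converge in $\X$. Then
\begin{equation}\label{equi}
\sup_nR_1(u_n)<\infty,\qquad\lim_{\kappa\to\infty}\limsup_{n\to\infty}R_\kappa(u_n)=0 .
\end{equation}
For each $\kappa\ge1$, the functions $\theta^\pm_{\kappa,n}$ converge in $\E$, and $\theta^\pm_{\kappa,n}-\theta_{1,n}$ converge uniformly.
\end{lemma}

\begin{proof}
Let $\vp_n=\Lambda_1u_n\to\vp$ in $\E$. By \eqref{Kf}, the numbers $R_\kappa(u_n)$ are bounded for $\kappa\ge1$. Given $\ve>0$, truncation and mollification provide $\psi\in C_c^\infty$ with $Q(\vp-\psi)<\ve$. Applying \eqref{Kf} to $u_n=(\vp_n-\psi)'+(\psi'+\vp_n)$ and using Lemma \ref{l-E}(b), we find
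\[
\limsup_nR_\kappa(u_n)\lesssim\ve+\kappa^{-2}\|\psi'+\vp\|_2^2 .
\]
This proves \eqref{equi}.

Fix $\kappa$ and a sign. The functions
\[
\omega_n:=\theta^\pm_{\kappa,n}-\vp_n=\Lambda_1(\theta^\pm_{\kappa,n}\pm2\kappa\sinh\theta^\pm_{\kappa,n})
\]
are bounded in $L^\infty$ and solve $\omega_n'=\vp_n\pm2\kappa\sinh(\omega_n+\vp_n)$. Hence $d=\omega_n-\omega_m$ solves $d'=\pm\lambda(x)d+f_{nm}$, where $\lambda\ge2\kappa$ and
\[
f_{nm}=\vp_n-\vp_m\pm2\kappa\big[\sinh(\omega_m+\vp_n)-\sinh(\omega_m+\vp_m)\big].
\]
By Lemma \ref{l-E}(a), $f_{nm}\to0$ in $L^1+L^2$ as $n,m\to\infty$. Since $|d|\le e^{-2\kappa|\cdot|}*|f_{nm}|$, the sequence $\omega_n$ converges in $L^2\cap L^\infty$. Both remaining claims follow, the first by Lemma \ref{l-E}(b).
\end{proof}

\section{Compactness and comparison of transfer matrices}

For a Schwartz solution $u$, let $\Phi=\int_{-\infty}^xu\,dy+\mathrm{const}$, normalized by $\Phi(0,0)=\theta_1(0,0)$. Then $\Phi_t=-u_{xx}+\frac12u^3$, so \eqref{weak} holds. Define
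\begin{equation}\label{defT}
N:=e^{-\theta_1\sigma_3/2}P,\qquad T(t,x;z):=N(t,x;z)\,e^{-\Theta\sigma_3}N(0,0;z)^{-1}.
\end{equation}
The matrix $e^{\theta_1(t,x)\sigma_3/2}Te^{-\theta_1(0,0)\sigma_3/2}$ is the solution of \eqref{lax} equal to $I$ at $(t,x)=(0,0)$. Consequently $T$ is entire in $z$, and
\begin{gather}
\det T=1,\qquad T(-z)=\sigma_3T(z)\sigma_3,\label{sym}\\
T(t,x;0)=e^{(\Phi-\theta_1)(t,x)\sigma_3/2}.\label{zero}
\end{gather}
In particular, every entry of $T$ is even or odd in $z$.

Let $\NN$ be the set of holomorphic functions $F$ on $\Pi$ such that $\log|F|\le H$ for some harmonic $H\ge0$ with $H(\kappa)=o(\kappa)$ as $\kappa\to+\infty$. This set is an algebra containing the bounded functions. It contains every $F$ with $\re F\ge0$, because then $F(\kappa)=O(\kappa)$ and we may take $H=\log|1+F|$.

\begin{lemma}\label{l-type}
Let $F$ be an even or odd entire function, let $H\ge0$ be harmonic in $\Pi$, and let $B$ be a constant. If $\log|F|\le H+B$ on $\Pi\cap\{|z|<2r\}$, then $\log|F|\le CH(r)+B$ on $\{|z|\le r\}$, where $C$ is absolute. In particular, if $F|_\Pi\in\NN$, then $F$ has exponential type zero.
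\end{lemma}

\begin{proof}
The integral of the Poisson kernel $\re z/|z-i\lambda|^2$ over $\Pi\cap\{|z|<2\}$ is at most $C/(1+\lambda^2)$. By the Poisson representation and scaling, the integral of $H$ over $\Pi\cap\{|z|<2r\}$ is therefore at most $Cr^2H(r)$. Now apply the sub-mean value inequality to $\log|F|$ on discs of radius $r$, and use $|F(-z)|=|F(z)|$.
\end{proof}

We call a matrix function on $\Pi$,
\[
N=\begin{pmatrix}q_1^+&q_1^-\\-q_2^+&q_2^-\end{pmatrix},
\]
\emph{admissible} if the $q_j^\pm$ belong to $\NN$, are positive on $(0,\infty)$, and satisfy $\re(q_1^\pm\overline{q_2^\pm})\ge1$. Put $m_\pm=q_1^\pm/q_2^\pm$. The last condition gives $\re m_\pm\ge|q_2^\pm|^{-2}$, and hence
\begin{equation}\label{det}
|\det N|=|q_2^+q_2^-|\,|m_++m_-|\ge2 .
\end{equation}

\begin{proposition}\label{p-normal}
Let $u_n$ be Schwartz solutions with $\sup_nR_1(u_n)<\infty$. Then $N_n$ and $T_n$ are uniformly bounded on compact subsets of $\R^2\times\Pi$ and $\R^2\times\C$, respectively. If \eqref{equi} holds, then every locally uniform limit of a subsequence of $N_n(t_n,x;\cdot)$ is admissible, for any $t_n$ and $x$.
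\end{proposition}

\begin{proof}
For the matrix $N$ in \eqref{defT}, Lemma \ref{l-jost} gives $|q_1^\pm+q_2^\pm|^2\ge|q_1^\pm|^2+|q_2^\pm|^2+2$. Thus
\[
H:=\log|q_1^++q_2^+|+\log|q_1^-+q_2^-|
\]
is a positive harmonic majorant of all the functions $\log|q_j^\pm|$. At $z=\kappa\ge1$,
\[
q_1^\pm+q_2^\pm=2(p_1^\pm p_2^\pm)^{1/2}\cosh\tfrac12(\theta_\kappa^\pm-\theta_1),
\]
and $|\theta^\pm_\kappa-\theta^\pm_1|\le\log\kappa$ by \eqref{pick}. So \eqref{jb} implies
\begin{equation}\label{H}
H(\kappa)\le\log(4\kappa)+2\kappa R_\kappa+2R_1 .
\end{equation}
Harnack's inequality now bounds $N_n$. By \eqref{defT} and \eqref{det}, each entry $F$ of $T_n(t,x;\cdot)$ satisfies
\[
\log|F|\le|\Theta|+H_n(t,x;\cdot)+H_n(0,0;\cdot)\quad\text{in }\Pi,
\]
so Lemma \ref{l-type} bounds $T_n$.

For the last claim, pass to a further subsequence along which $H_n(t_n,x;\cdot)$ converges. By \eqref{H} and \eqref{equi}, its limit is $o(\kappa)$ on the positive axis, so the limiting entries lie in $\NN$. The inequality $\re(q_1^\pm\overline{q_2^\pm})\ge1$ passes to the limit, and it preserves strict positivity on $(0,\infty)$.
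\end{proof}

For a single Schwartz solution, $e^{2\kappa x}q_j^-/q_j^+$ increases with $x$. The next proposition will extend this monotonicity to two different limits of solutions.

\begin{proposition}\label{p-comp}
Let $N$ and $\widetilde N$ be admissible and let $\ell>0$. Suppose that $M:=\widetilde Ne^{-\ell z\sigma_3}N^{-1}$ extends to an entire function satisfying \eqref{sym}. Then
\[
\frac{q_j^-(\kappa)}{q_j^+(\kappa)}\le e^{2\kappa\ell}\,\frac{\widetilde q_j^{\,-}(\kappa)}{\widetilde q_j^{\,+}(\kappa)},\qquad\kappa>0,\quad j=1,2 .
\]
\end{proposition}

\begin{proof}
Interchanging the indices $1$ and $2$ conjugates $M$ by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and preserves the hypotheses. So we may take $j=1$.

\emph{Step 1: jump measures.} We say that a holomorphic function $F$ on $\C\setminus i\R$ has \emph{jump} $\mu$, where $\mu$ is a Radon measure, if for every $r$ the function
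\[
F(z)-\int_{-r}^r\frac{d\mu(\lambda)}{z-i\lambda}
\]
extends holomorphically to $\{|z|<r\}$. The jump is unique by Stieltjes inversion, and it is even when $F$ is odd. If $E$ is entire, then $EF$ has jump $E(i\lambda)\mu$, because the difference quotients of $E$ are entire.

Suppose that $\re F\ge0$ in $\Pi$, and extend $F$ by $F(z)=-\overline{F(-\bar z)}$. By the Herglotz theorem, $F$ has a jump $\mu\ge0$ with $\int(1+\lambda^2)^{-1}d\mu<\infty$. If $F$ is also real on $(0,\infty)$, then it is odd and
\begin{equation}\label{herg}
F(z)=cz+\int\frac{z\,d\mu(\lambda)}{z^2+\lambda^2},\qquad c\ge0 .
\end{equation}

\emph{Step 2: the Weyl matrix.} Let $D=\det N=\det\widetilde N$ and
\[
G_{11}=\frac{q_1^+q_1^-}D,\qquad G_{12}=\frac{i(q_1^+q_2^--q_2^+q_1^-)}{2D},\qquad G_{22}=\frac{q_2^+q_2^-}D .
\]
For all $\alpha,\beta\in\C$,
\begin{equation}\label{form}
\alpha^2G_{11}+2\alpha\beta G_{12}+\beta^2G_{22}=(\alpha q_1^+-i\beta q_2^+)(\alpha q_1^-+i\beta q_2^-)/D .
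\end{equation}
For $\alpha=1$ and real $\beta$ this equals $[(m_+-i\beta)^{-1}+(m_-+i\beta)^{-1}]^{-1}$, which has positive real part. By homogeneity and continuity, \eqref{form} has nonnegative real part for all real $\alpha,\beta$. Extend the $G_{jk}$ by the reflection of Step 1. Then $G_{11}$ and $G_{22}$ are odd, $G_{12}$ is even, and their jumps $\mu_{jk}$ form a real, positive semidefinite matrix measure. Define $\widetilde G_{11}$ and $\widetilde\mu_{11}$ from $\widetilde N$ in the same way.

\emph{Step 3: the mixed term.} Write the first row of $M$ as $(\alpha(z),i\beta(z))$. The matrix $M$ is real on the real axis. By \eqref{sym}, $\alpha$ is even, $\beta$ is odd, and both are real on $i\R$. The first row of $MN=\widetilde Ne^{-\ell z\sigma_3}$ reads
\[
\alpha q_1^+-i\beta q_2^+=e^{-\ell z}\widetilde q_1^{\,+},\qquad\alpha q_1^-+i\beta q_2^-=e^{\ell z}\widetilde q_1^{\,-}.
\]
Let $A:=e^{-\ell z}\widetilde q_1^{\,+}q_1^-/D$ in $\Pi$, extended as an odd function. The identities
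\[
A=\alpha G_{11}+\beta(G_{12}-i/2),\qquad\widetilde G_{11}=\alpha^2G_{11}+2\alpha\beta G_{12}+\beta^2G_{22}
\]
hold in $\Pi$, and by parity in $\C\setminus i\R$. Thus $A$ has the even jump $\mu_A=\alpha\mu_{11}+\beta\mu_{12}$, where $\alpha$ and $\beta$ are evaluated at $i\lambda$. For every $\tau\in\R$,
\begin{equation}\label{pos}
\mu_{11}+2\tau\mu_A+\tau^2\widetilde\mu_{11}=(1+\tau\alpha)^2\mu_{11}+2(1+\tau\alpha)\tau\beta\,\mu_{12}+\tau^2\beta^2\mu_{22}\ge0 .
\end{equation}
In particular $2|\mu_A|\le\mu_{11}+\widetilde\mu_{11}$, so we may define
\[
A_0(z):=\int\frac{z\,d\mu_A(\lambda)}{z^2+\lambda^2}.
\]

\emph{Step 4: conclusion.} The function $A-A_0$ is odd and has zero jump, so it is entire. We have $A\in\NN$ by \eqref{det}. We also have $A_0\in\NN$, since $A_0$ is a difference of two functions with nonnegative real part. By Lemma \ref{l-type}, the even entire function $(A-A_0)/z$ has exponential type zero.

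As $\kappa\to\infty$, dominated convergence gives $A_0(\kappa)=o(\kappa)$. Moreover $|A(\kappa)|\le e^{-\ell\kappa+o(\kappa)}\to0$, which is where $\ell>0$ is essential. An entire function of exponential type zero that is bounded on a line is constant, by the Phragm\'en--Lindel\"of principle. Hence $A=A_0$.

Now \eqref{herg} and \eqref{pos} give $G_{11}(\kappa)+2\tau A(\kappa)+\tau^2\widetilde G_{11}(\kappa)\ge0$ for all real $\tau$. Therefore $A(\kappa)^2\le G_{11}(\kappa)\widetilde G_{11}(\kappa)$, which is the desired inequality.
\end{proof}

\section{Proof of Theorem \ref{th-main}}

In the next two propositions, $u_n$ is any sequence of Schwartz solutions such that $u_n(0)$ converges in $\X$.

\begin{proposition}\label{p-unique}
Let $t_n\to t$. For all $x$ outside a countable set, $N_n(t_n,x;\cdot)$ and $T_n(t_n,x;\cdot)$ converge locally uniformly in $\Pi$ and in $\C$, respectively.
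\end{proposition}

\begin{proof}
By Lemma \ref{l-data} and \eqref{ric}, the products $q_1^\pm q_2^\pm$ and the quotients $q_1^\pm/q_2^\pm$ of the entries of $N_n(0,0;\kappa)$ converge for $\kappa\ge1$. By Proposition \ref{p-normal} and Vitali's theorem, the whole sequence $N_n(0,0;\cdot)$ converges in $\Pi$.

Let $(N,T)$ be a limit of $(N_n,T_n)(t_n,x;\cdot)$ along one subsequence. Let $(\widetilde N,\widetilde T)$ be a limit of $(N_n,T_n)(t_n,\widetilde x;\cdot)$ along another. Both $N$ and $\widetilde N$ are admissible. In \eqref{defT} the factors at $(0,0)$ and the cubic phases have the same limits along both subsequences. Hence
\begin{equation}\label{cancel}
\widetilde Ne^{-(\widetilde x-x)z\sigma_3}N^{-1}=\widetilde TT^{-1},
\end{equation}
and the right side is entire and satisfies \eqref{sym}.

Fix $j$ and $\kappa>0$, and put $h_n(x)=e^{2\kappa x}(q_{j,n}^-/q_{j,n}^+)(t_n,x;\kappa)$. Since the two subsequences were arbitrary, Proposition \ref{p-comp} shows that
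\[
\limsup_nh_n(x)\le\liminf_nh_n(\widetilde x)\qquad\text{whenever }x<\widetilde x .
\]
So the open intervals $(\liminf h_n(x),\limsup h_n(x))$ are pairwise disjoint, and only countably many are nonempty. Thus, for $x$ outside a countable set, $h_n(x)$ converges for $j=1,2$ and all rational $\kappa>0$.

Fix such an $x$ and take $\widetilde x=x$ in \eqref{cancel}. At rational $\kappa$, corresponding rows of $N$ and $\widetilde N$ are proportional. Hence the entire matrix $\widetilde NN^{-1}$ has the form $\operatorname{diag}(F,1/F)$. The function $F$ is even, has no zeros, and has exponential type zero by Lemma \ref{l-type}. It is therefore a positive constant. The normalization in \eqref{defT} gives $q_1^-(1)=q_2^-(1)$, and likewise for $\widetilde N$, so $F=1$. All subsequential limits thus coincide.
\end{proof}

\begin{proposition}\label{p-conv}
The sequences $\Phi_n$ and $\theta_{\kappa,n}$, $\kappa\ge1$, converge in $C(\R;L^2_{loc})$. The sequence $u_n$ converges in $L^2_{loc}(\R^2)$.
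\end{proposition}

\begin{proof}
By \eqref{zero} and Proposition \ref{p-normal}, $\Phi_n-\theta_{1,n}$ is uniformly bounded on compact subsets of $\R^2$. By \eqref{pick}, the function $\theta_{\kappa,n}-\theta_{1,n}=\log(q_{1,n}^-/q_{2,n}^-)(\kappa)$ is bounded by $\log\kappa$.

Let $t_n\to t$. By Proposition \ref{p-unique}, both differences converge at $(t_n,x)$ for almost every $x$. Hence $(\Phi_n-\theta_{\kappa,n})(t_n)$ converges in $L^2_{loc}$ for every $\kappa\ge1$. By \eqref{miura} and \eqref{equi}, $\limsup_n\|\theta_{\kappa,n}(t_n)\|_2\to0$ as $\kappa\to\infty$. So $\Phi_n(t_n)$ is Cauchy in $L^2_{loc}$, and then so is each $\theta_{\kappa,n}(t_n)$.

If the convergence were not locally uniform in time, there would be $n_k,m_k\to\infty$ and a convergent sequence $t_k$ such that $\Phi_{n_k}(t_k)-\Phi_{m_k}(t_k)\not\to0$. This contradicts the previous paragraph, applied to the solutions $u_{n_1},u_{m_1},u_{n_2},u_{m_2},\dots$ and the times $t_1,t_1,t_2,t_2,\dots$. The same reasoning applies to $\theta_{\kappa,n}$.

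Let $B\subset\R^2$ be compact. The functions $s_{\kappa,n}$ converge in measure on $B$. They are bounded in $L^3(B)$ by \eqref{smooth}, since $|s_\kappa|^3\lesssim1+J_\kappa$. Hence they converge in $L^2(B)$. Finally,
\[
\|u_n-2\kappa s_{\kappa,n}\|_{L^2(B)}^2=\|\theta_{\kappa,n}'\|^2_{L^2(B)}\le C_BR_\kappa(u_n),
\]
so \eqref{equi} shows that $u_n$ is Cauchy in $L^2(B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-main}]
By Proposition \ref{p-conv}, $u_n=\partial_x\Phi_n$ converges in the space \eqref{space}. Interlacing two approximating sequences shows that the limit depends only on $u_0$. Continuity in $u_0$ follows by a diagonal argument.

By \eqref{equiv} and conservation of $R_1$, the numbers $Q(\Lambda_1u_n(t))$ are bounded uniformly in $n$ and $t$. The functional $Q$ is convex and lower semicontinuous on $L^2$, hence weakly lower semicontinuous, so the bound passes to $u(t)$. In particular $u(t)$ is bounded in $H^{-1}$, and thus $u(t)\to u_0$ in $\mathcal S'$ as $t\to0$.

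For (a) and (b), take as $u_n(0)$ the regularizations of Lemma \ref{l-reg} and apply Proposition \ref{p-kato}. In case (a), $u_n$ is bounded in $L^4_{loc}(\{t>0\})$. It therefore converges in $L^3_{loc}(\{t>0\})$, and we can pass to the limit in \eqref{mkdv}. In case (b), all $x$-derivatives of $u$ are locally bounded on $\{t>0\}$, and the equation gives smoothness in $t$.
\end{proof}

\section{Proof of Theorem \ref{th-crit}}

We start with the examples.

\begin{proposition}\label{p-ex}
The data listed in Theorem \ref{th-crit} belong to $\X_c$. For $h\in H^{-1/2}$ and $\kappa\ge1$,
\begin{equation}\label{trud}
Q(\Lambda_\kappa h)\le C(\|h\|_{H^{-1/2}})\|\Lambda_\kappa h\|_2^2,\qquad[h]\le C(\|h\|_{H^{-1/2}}).
\end{equation}
Moreover, $u_{a,b}\in\X$ if and only if $|b|<1$, and in this range $(a,b)\mapsto u_{a,b}\in\X$ is continuous.
\end{proposition}

\begin{proof}
For a measure of total variation $\|\mu\|$, we have $\|\Lambda_\kappa\mu\|_\infty\le\|\mu\|$ and $\kappa\|\Lambda_\kappa\mu\|_2^2\le\|\mu\|^2$. So $[\mu]<\infty$.

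For \eqref{trud}, expand $\cosh$ in its power series and use the inequality of \cite{Oz},
\[
\|\vp\|_p\le Cp^{1/2}\|\vp\|_2^{2/p}\|\vp\|_{\dot H^{1/2}}^{1-2/p},\qquad 2\le p<\infty,
\]
together with $\|\Lambda_\kappa h\|_{\dot H^{1/2}}+\kappa^{1/2}\|\Lambda_\kappa h\|_2\lesssim\|h\|_{H^{-1/2}}$.

Suppose that $|\widehat f|\le\pi b$ with $0<b<1$. Then $|\widehat{\Lambda_\kappa f}|\le\pi b(\kappa^2+\xi^2)^{-1/2}$. The right side is the Fourier transform of $bK_0(\kappa|x|)$, where $K_0$ is the modified Bessel function. Applying Plancherel's theorem to $j$-th powers gives $\|\Lambda_\kappa f\|_{2j}\le\|bK_0(\kappa|\cdot|)\|_{2j}$ for all integers $j\ge1$; this is the Hardy--Littlewood majorant property. Summing the series, we get $[f]\le Q(bK_0(|\cdot|))$. This is finite, since $K_0(x)=-\log x+O(1)$ near $0$ and $K_0$ decays exponentially.

Next, let $\psi=\Lambda_1\pv(1/x)$, and let $\zeta\in C_c^\infty$ equal $1$ near $0$. Then $(1+\partial_x)(\psi-\zeta\log|x|)\in L^2$, so $\psi-\zeta\log|x|\in H^1$. Together with Lemma \ref{l-E}(d), this proves the claims about $u_{a,b}$. For $f=\sum b_j\,\pv(x-x_j)^{-1}$ we have $\Lambda_\kappa f=\sum b_j\psi(\kappa(x-x_j))$. At each $x$, all terms except at most one are bounded by a constant independent of $x$ and $\kappa\ge1$. Hence $[f]\le C_f\sum Q(b_j\psi)<\infty$.

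For both kinds of $f$ we also have $[pf]<\infty$ for some $p>1$. Since $[\,\cdot\,]$ is convex and is finite on all multiples of $\mu$ and $h$, it is finite at $\mu+h+f$.
\end{proof}

The gain in the critical class comes from the strict inequality in \eqref{pick}.

\begin{proposition}\label{p-gain}
Given $K$, there is $\nu\in(0,1)$ such that every Schwartz solution with $[u(0)]\le K$ satisfies, for all $t$ and $\kappa\ge1$,
\begin{gather}
\kappa R_\kappa+[u(t)]\le C(K),\qquad\int(c_1-\kappa^\nu)_+\,dx\le C(K)\kappa^{\nu-1},\label{ui}\\
J_1+c_1u^2\le C\kappa^\nu J_\kappa+C_\kappa\min(1,\rho_1+\rho_\kappa).\label{split}
\end{gather}
On $\{u\in\X:[u]\le K\}$, convergence in $H^{-1}$ implies convergence in $\X$.
\end{proposition}

\begin{proof}
The first bound follows from \eqref{equiv} and conservation of $R_\kappa$. By \eqref{pick}, there is then $\nu=\nu(K)\in(0,1)$ with $|\theta_\kappa-\theta_1|\le\nu\log\kappa$. So $c_1\le\kappa^\nu c_\kappa=\kappa^\nu+\kappa^\nu\rho_\kappa$, which completes \eqref{ui}.

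Since $\theta_1'+2s_1=u=\theta_\kappa'+2\kappa s_\kappa$,
\[
J_1+c_1u^2\lesssim c_1(\theta_\kappa')^2+\kappa^2c_1s_\kappa^2+c_1s_1^2 .
\]
The first term is at most $\kappa^\nu J_\kappa$. Where $\rho_\kappa\ge1$, each of the other two is at most $\kappa^{2+\nu}c_\kappa^3\lesssim\kappa^\nu J_\kappa$. Where $\rho_\kappa<1$, we have $c_1\le2\kappa$, and they are at most $C_\kappa\min(1,\rho_1+\rho_\kappa)$. This proves \eqref{split}.

By \eqref{ui} and the last bound in \eqref{equiv}, $\int(\cosh\Lambda_1u-L)_+\to0$ as $L\to\infty$, uniformly over Schwartz functions with $[u]\le K$. Lemma \ref{l-reg} and Fatou's lemma extend this to all $u$ with $[u]\le K$. The last claim now follows from Lemma \ref{l-E}(d).
\end{proof}

\begin{proposition}\label{p-tight}
If Schwartz solutions satisfy $[u_n(0)]\le K$ and $u_n(0)\to u_0$ in $H^{-1}$, then $u_n\to S(\cdot)u_0$ in $C(\R;\X)$.
\end{proposition}

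\begin{proof}
Fatou's lemma gives $[u_0]\le K$, so $u_n(0)\to u_0$ in $\X$. Let $\chi_L=\chi(\cdot/L)$, where $\chi\ge0$ is smooth, vanishes on $[-1,1]$ and equals $1$ outside $[-2,2]$. For $|t|\le\tau$ and $\kappa,L\ge1$, the relations \eqref{tested}, \eqref{split}, \eqref{smooth} and \eqref{ui} give
\[
\int\rho_{1,n}(t)\chi_L\le\int\rho_{1,n}(0)\chi_L+C_{K,\tau}\,\kappa^{\nu-1}+C_{K,\tau,\kappa}\,L^{-1}.
\]
The functions $\rho_{1,n}(0)$ converge in $L^1$ by Lemma \ref{l-data}. Choosing first $\kappa$ and then $L$ large, we make the right side small uniformly in $n$.

Let $t_n\to t$. This tightness and Proposition \ref{p-conv} show that $\theta_{1,n}(t_n)$ converges in $L^2$. By \eqref{ui} and Lemma \ref{l-E}(d), it converges in $\E$. By Lemma \ref{l-E}(a),(c), the functions $u_n(t_n)=(\theta_{1,n}'+2s_{1,n})(t_n)$ converge in $\X$, necessarily to $S(t)u_0$. As $t_n$ was arbitrary, the limit is continuous in $t$ and the convergence is locally uniform.
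\end{proof}

\begin{proof}[Proof of Theorem \ref{th-crit}]
Let $u_0\in\X_c$, and let $u_n(0)$ be the regularizations of Lemma \ref{l-reg}. Proposition \ref{p-tight} applies to them. The bound on $[u(t)]$ follows from \eqref{ui} and Fatou's lemma. Continuity on $\{[u_0]\le K\}$ follows from Proposition \ref{p-tight} by a diagonal argument. Since $u_n(s)\to S(s)u_0$ in $\X$, Theorem \ref{th-main} applied to $u_n(s+\cdot)$ gives $S(t)S(s)u_0=S(t+s)u_0$.

Let $\Phi=\lim\Phi_n$, and let $B\subset\R^2$ be compact. On $B$ we have $e^{\pm\Phi_n}\lesssim c_{1,n}$, because $\Phi_n-\theta_{1,n}$ is bounded there. By \eqref{ui}, \eqref{split} and \eqref{smooth}, the function $c_{1,n}(1+u_n^2)$ is at most $C_\kappa$ plus a function of $L^1(B)$ norm $O(\kappa^{\nu-1})$. Hence $e^{\pm\Phi_n}$ and $e^{\pm\Phi_n}u_n^2$ are uniformly integrable on $B$. They converge in measure by Proposition \ref{p-conv}, and so in $L^1(B)$. Thus \eqref{weak} passes to the limit.
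\end{proof}

\section{Proof of Theorem \ref{th-ss}}

\begin{proposition}\label{p-profile}
For $|b|<1$ and $t>0$,
\[
S(t)u_{a,b}=-2(3t)^{-1/3}v_{a,b}\big(x(3t)^{-1/3}\big),
\]
where $v_{a,b}$ is a smooth real solution of $v''=xv+2v^3+b/2$ on $\R$ that tends to $0$ at $+\infty$. The value $v_{a,b}(0)$ is continuous in $(a,b)$.
\end{proposition}

\begin{proof}
Scaling acts continuously on $\X$ by Lemma \ref{l-E}(c), and it maps Schwartz solutions to Schwartz solutions. Since it fixes $u_{a,b}$, uniqueness in Theorem \ref{th-main} shows that the solution is self-similar. It is smooth for $t>0$ by part (b) of that theorem. By Proposition \ref{p-kato}, its profile $v$ lies in $H^m(-1,\infty)$ for all $m$, with bounds locally uniform in $(a,b)$. These bounds and continuity in $H^{-1}_{loc}$ give the continuity of $v(0)$.

Equation \eqref{mkdv} becomes $v'''=(xv+2v^3)'$. So $v''=xv+2v^3-\alpha$ for some constant $\alpha$, and $xv(x)\to\alpha$ as $x\to+\infty$. Therefore $u(t,x)\to-2\alpha/x$ locally uniformly in $x>0$ as $t\to0^+$. This forces $\alpha=-b/2$.
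\end{proof}

\begin{proof}[Proof of Theorem \ref{th-ss}]
Let $\widetilde v_{a,b}$ be the profile in \eqref{ss}. On $\R\times(-1,1)$ define
\[
\Gamma(a,b)=(b,v_{a,b}(0)),\qquad\widetilde\Gamma(a,b)=(b,\widetilde v_{a,b}(0)).
\]
The map $\Gamma$ is continuous by Proposition \ref{p-profile}. The map $\widetilde\Gamma$ is continuous too. Indeed, away from its poles a Painlev\'e II transcendent depends continuously on $\alpha$ and on its Stokes multipliers \cite{FIKN}. For $v(\cdot;\alpha,k)$ these multipliers are $-\sin\pi\alpha\mp ik$ and $0$, and there are no real poles \cite{DK}.

Suppose that two profiles $v_1,v_2$, taken from either family, have the same $b$ and the same value at $0$. Their difference $d$ solves
\[
d''=\big(x+2(v_1^2+v_1v_2+v_2^2)\big)d .
\]
Thus $d^2$ is convex on $[0,\infty)$ and vanishes at both ends. So $d=0$ there, and hence on $\R$. The two solutions then have the same initial value, and so the same $a$.

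It follows that $\widetilde\Gamma$ is injective, and its range is open by invariance of domain. It also follows that the closed set $\{\Gamma=\widetilde\Gamma\}$ equals the open set $\Gamma^{-1}(\operatorname{ran}\widetilde\Gamma)$. This set contains $(0,0)$, where both profiles vanish. By connectedness $\Gamma=\widetilde\Gamma$, and therefore $v_{a,b}=\widetilde v_{a,b}$.

Now let $|b|\ge1$. Then $u_{a,b}\notin\X$ by Proposition \ref{p-ex}. Suppose that a solution of \eqref{weak} with the stated properties exists. For $\chi\in C_c^\infty$, the function $t\mapsto\int\chi\cosh\Phi\,dx$ has an integrable derivative near $t=0$. Hence $\int_{-1}^1\cosh\Phi(t_n)\,dx$ is bounded along some $t_n\to0^+$. A subsequence of $\Phi(t_n)$ converges weakly in $L^2(-1,1)$ to a primitive $\Phi_0=b\log|x|+O(1)$ of $u_{a,b}$. By convexity, $\cosh\Phi_0\in L^1(-1,1)$, which contradicts $|b|\ge1$.
\end{proof}

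\section{Proof of Theorem \ref{th-sob}}

\begin{proof}[Proof of part {\rm(a)}]
Let $u_n$ be Schwartz solutions with $u_n(0)\to u_0$ in $H^{-1/2}$. In this proof, constants may depend on $\sup_n\|u_n(0)\|_{H^{-1/2}}$. By \eqref{trud} and Proposition \ref{p-tight}, $u_n\to u$ in $C(\R;H^{-1})$. By \eqref{equiv} and \eqref{trud},
\[
\|\Lambda_\kappa u_n(t)\|_2^2\lesssim R_\kappa(u_n)\lesssim\|\Lambda_\kappa u_n(0)\|_2^2,\qquad\kappa\ge1 .
\]
As in \cite{KVZ}, we integrate in $\kappa$. For $L\ge1$ this gives
\begin{equation}\label{freq}
\int\frac{|\widehat u_n(t,\xi)|^2}{L+|\xi|}\,d\xi\lesssim\int_L^\infty R_\kappa(u_n)\,d\kappa\lesssim\int\frac{|\widehat u_n(0,\xi)|^2}{L+|\xi|}\,d\xi .
\end{equation}
The case $L=1$ is the a priori bound. As $L\to\infty$, the right side tends to $0$ uniformly in $n$. So the high frequencies of $u_n(t)$ are uniformly small in $H^{-1/2}$, and $u_n\to u$ in $C(\R;H^{-1/2})$. Continuity in $u_0$ follows by a diagonal argument.

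If $|u_n|>4\kappa$, then $|\theta_{\kappa,n}'|>2\kappa$ or $|s_{\kappa,n}|>1$. In both cases $J_{\kappa,n}\gtrsim\kappa^2$. For compact $B\subset\R^2$, the estimate \eqref{smooth} thus gives $|B\cap\{|u_n|>4\kappa\}|\le C_B\kappa^{-2}R_\kappa(u_n)$. Consequently
\[
\iint_B\big(|u_n|^3-(4L)^3\big)_+\le C_B\int_L^\infty R_\kappa(u_n)\,d\kappa .
\]
By \eqref{freq}, $|u_n|^3$ is uniformly integrable on $B$. Hence $u_n\to u$ in $L^3(B)$, and $u$ solves \eqref{mkdv}.
\end{proof}

\begin{proof}[Proof of part {\rm(b)}]
Take $0\le\eta\in C_c^\infty(0,1)$ with $\int\eta=1$, monotone on each side of its maximum. Put
\[
w_n=1+n\eta(nx),\qquad u_n(0)=(\log w_n)' .
\]
The datum has mean zero, support in $[0,1/n]$, and $L^1$ norm $O(\log n)$. So $|\widehat u_n(0,\xi)|\lesssim(|\xi|/n)^\ve\log n$ for $0<\ve\le1$, and $u_n(0)\to0$ in $H^s$ for all $s<-1/2$. Also $Q(\log w_n)\le\frac12\int(w_n-1)=\frac12$, so $R_\kappa(u_n)\lesssim1$ by \eqref{Kf}.

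At time $0$ we have $\theta^-_{\kappa,n}(0,0)=0$. By \eqref{ric}, the function $y=w_n\exp(-\theta^+_{\kappa,n}(0,\cdot))$ solves
\[
y'=-\kappa(w_n-y^2/w_n),\qquad y(1/n)=1 .
\]
Hence $0<y\le1+2\kappa$ on $[0,1/n]$, and $y(0)\to1+\kappa$. So the directions of the two columns of $N_n(0,0;\kappa)$ tend to $(1,-1-\kappa)^\top$ and $(1,1)^\top$.

Suppose that $u_n(t)\to0$ in $\mathcal D'$ for some $t>0$. By Proposition \ref{p-kato} with $m=1$, the convergence is locally uniform. For $r>0$, the equation \eqref{ric} gives
\[
|\theta^\pm_{\kappa,n}(t,0)|\le e^{-2\kappa r}|\theta^\pm_{\kappa,n}(t,\pm r)|+\int_{-r}^r|u_n(t)|\,dx .
\]
Average over $r\in[L,L+1]$, use $\|\theta^\pm_{\kappa,n}\|_2\lesssim1$, and let $n\to\infty$ and then $L\to\infty$. We obtain $\theta^\pm_{\kappa,n}(t,0)\to0$. So the directions of the columns of $N_n(t,0;\kappa)$ tend to $(1,-1)^\top$ and $(1,1)^\top$.

By Proposition \ref{p-normal}, a subsequence of $T_n(t,0;\cdot)$ converges to an entire matrix $T$ satisfying \eqref{sym}. By \eqref{defT}, for $\kappa>0$,
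\[
T(\kappa)(1,-1-\kappa)^\top\in\C(1,-1)^\top,\qquad T(\kappa)(1,1)^\top\in\C(1,1)^\top .
\]
The second relation extends to all complex $\kappa$ by analyticity. The symmetry in \eqref{sym} then gives $T(\kappa)(1,-1)^\top\in\C(1,-1)^\top$. Thus $T(\kappa)$ maps two independent vectors into one line, contradicting $\det T=1$.
\end{proof}

\section{Appendix}

We first record the properties of $\E$ and $\X$ used above. Note that convergence in $\E$ implies convergence in $L^2$.

\begin{lemma}\label{l-E}
{\rm(a)} The maps $\vp\mapsto e^{\pm\vp}-1$ are continuous from $\E$ to $L^1+L^2$.

{\rm(b)} Addition is continuous from $\E\times(L^2\cap L^\infty)$ to $\E$, and
\[
Q(\vp+\psi)\le C(\|\psi\|_\infty)\big(Q(\vp)+\|\psi\|_2^2\big).
\]

{\rm(c)} The map $(\vp,g)\mapsto\vp'+g$ is continuous from $\E\times(L^1+L^2)$ to $\X$.

{\rm(d)} If $\vp_n\to\vp$ in $L^2$ and $\sup_n\int(\cosh\vp_n-L)_+\to0$ as $L\to\infty$, then $\vp_n\to\vp$ in $\E$.
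\end{lemma}

\begin{proof}
With $f=\sinh(\vp/2)$ we have $e^{\pm\vp/2}-1=\sqrt{1+f^2}-1\pm f$. So $\vp\mapsto e^{\pm\vp/2}-1$ is Lipschitz from $\E$ to $L^2$, and squaring gives (a). Part (b) follows from
\[
e^{\pm(\vp+\psi)/2}-1=e^{\pm\psi/2}(e^{\pm\vp/2}-1)+(e^{\pm\psi/2}-1).
\]
Part (c) follows from (b) and $\Lambda_1(\vp'+g)=\vp+\Lambda_1(g-\vp)$, since $\Lambda_1$ is bounded from $L^1+L^2$ to $L^2\cap L^\infty$.

For (d), let $\vp^L$ be the truncation of $\vp$ at the levels $\pm\operatorname{arcosh}L$. Then $\vp_n^L\to\vp^L$ in $\E$ for each $L$. The squared distance from $\vp_n$ to $\vp_n^L$ is at most $\frac12\int(\cosh\vp_n-L)_+$. The corresponding integral for $\vp$ is controlled by Fatou's lemma.
\end{proof}

\begin{lemma}\label{l-reg}
Let $\eta_n\ge0$ be a standard mollifier supported in $[-1/n,1/n]$. Let $\zeta_n=\zeta(\cdot/n)$, where $\zeta\in C_c^\infty$, $0\le\zeta\le1$, and $\zeta=1$ near $0$. For $u\in\X$, the functions $u_n=\zeta_n(\eta_n*u)$ converge to $u$ in $\X$, and
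\[
Q(\Lambda_1u_n)\le C(Q(\Lambda_1u)),\qquad[u_n]\le C([u]),\qquad\|u_n\|_{H^m(x_0+1,\infty)}\le C_m\|u\|_{H^m(x_0,\infty)},
\]
whenever the quantities on the right are finite.
\end{lemma}

\begin{proof}
For $\kappa\ge1$ let $\psi_n=\eta_n*\Lambda_\kappa u$. Then $\Lambda_\kappa u_n=\zeta_n\psi_n-\Lambda_\kappa(\zeta_n'\psi_n)$. The last term is $O(n^{-1}\|\Lambda_\kappa u\|_2)$ in $L^2\cap L^\infty$. By Jensen's inequality,
\[
\int(\cosh(\zeta_n\psi_n)-L)_+\le\int(\cosh\Lambda_\kappa u-L)_+,\qquad L\ge1 .
\]
The convergence and the first two bounds follow from Lemma \ref{l-E}(b),(d). The third bound follows from the Leibniz rule.
\end{proof}

The last result is a version of the propagation of regularity of Isaza, Linares and Ponce \cite{ILP}, which builds on Kato's smoothing identity \cite{Ka}. We include a proof because our constants must not involve a global Sobolev norm.

\begin{proposition}\label{p-kato}
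Let $m\ge0$ be an integer. Consider a family of Schwartz solutions for which $R_1(u)$ and $\|u(0)\|_{H^m(x_0,\infty)}$ are bounded. This family is bounded in $L^4_{loc}(\{t>0\})$, and in $L^\infty([\tau_0,\tau];H^m(y,\infty))$ for all $0<\tau_0<\tau$ and $y\in\R$.
\end{proposition}

\begin{proof}
We use identities of the form $\partial_tD_k+\partial_x^3E_k=\partial_xF_k$. For $k=0,1$, direct computation (cf.\ \cite{Tao}) gives
\begin{align*}
D_0=E_0&=u^2,&F_0&=3u_x^2+\tfrac34u^4,\\
D_1=E_1&=u_x^2+\tfrac14u^4,&F_1&=3u_{xx}^2+6u^2u_x^2+\tfrac14u^6 .
\end{align*}
For $k\ge2$, the polynomial conservation laws \cite{MGK} provide a conserved density $D_k=(\partial_x^ku)^2+d_k$. Here $d_k$ is a sum of differential monomials of degree at least $4$, each with at most $2k-2$ derivatives in total. Taking $E_k=(\partial_x^ku)^2$, we get $F_k=3(\partial_x^{k+1}u)^2+f_k$, where the monomials of $f_k$ have degree at least $4$ and at most $2k$ derivatives.

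Let $\mathcal M$ be a monomial of degree at least $2$ with at most $2l$ derivatives, $l\ge1$. Let $\omega$ be smooth, bounded with all its derivatives, and supported in an interval or half-line $I$. Then
\begin{equation}\label{gn}
\Big|\int\omega\mathcal M\Big|\le C(\|u\|_{L^\infty(I)})\,\|u\|_{H^l(I)}^2,
\end{equation}
uniformly under translations of $\omega$ and $I$. To see this, integrate by parts until every factor has order at most $l$. Then apply H\"older's inequality and the Gagliardo--Nirenberg bound $\|\partial^ju\|_{L^p}\lesssim\|u\|_{L^\infty}^{1-2/p}\|u\|_{H^l}^{2/p}$ on $I$, which holds for $2\le p\le2l/j$.

Fix $\tau,c>0$. We claim that for $0\le k\le m$ and every $y>x_0$, the quantities
\begin{equation}\label{ind}
\sup_{0\le t\le\tau}\|u(t)\|_{H^k(y-ct,\infty)},\qquad\int_0^\tau\|u(t)\|_{H^{k+1}(y-ct,\,y+1-ct)}^2\,dt
\end{equation}
are bounded over the family. Choose a nondecreasing $\chi$ with $\chi(x_0)=0$, $\chi'\in C_c^\infty(x_0,\infty)$, and $\chi'=1$ on $[y,y+1]$. With $\chi$ evaluated at $x+ct$,
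\[
\frac d{dt}\int D_k\chi+\int F_k\chi'=\int(E_k\chi'''+cD_k\chi').
\]
For $k=0$, the right side is bounded in $L^1(0,\tau)$ by Lemma \ref{l-flux}. This gives \eqref{ind}, together with a bound on $\iint u^4\chi'$. For $k=1$, the right side is bounded in $L^1(0,\tau)$ by the case $k=0$, and the terms of $D_1$ and $F_1$ are nonnegative.

For $k\ge2$, the case $k-1$ bounds $u$ in $L^\infty$ on the support of $\chi$. By \eqref{gn} with $l=k-1$, the integral $\int d_k\chi$ is bounded uniformly in $t$. By \eqref{gn} with $l=k$, both $\int f_k\chi'$ and the right side are bounded in $L^1(0,\tau)$. Integration in time proves the claim. Since $c$ is arbitrary, the proposition follows.
\end{proof}

\end{document}
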